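\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\A{\mathbb A}\def\C{\mathbb C}\def\F{\mathbb F}\def\PP{\mathbb P}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cC{\mathcal C}\def\cF{\mathcal F}\def\cL{\mathcal L}\def\cP{\mathcal P}
\def\cS{\mathcal S}\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\sB{\mathsf B}\def\sD{\mathsf D}\def\sE{\mathsf E}\def\sK{\mathsf K}
\def\sP{\mathsf P}\def\sR{\mathsf R}\def\sT{\mathsf T}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fq{\mathfrak q}
\def\e{\mathbf e}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Av}{\mathbf E}

\begin{document}

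\title[Non-vanishing of twisted $L$-functions]
{Non-vanishing of almost all twists of a modular $L$-function to moduli with many prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic newform of even weight. It is expected that $L(1/2,f,\chi)\ne0$ for $100\%$ of the primitive characters $\chi$ modulo $q$ as $q\to\infty$. We prove this for all smooth moduli, and for all squarefree moduli whose number of prime factors tends to infinity. Earlier results, from D.~Rohrlich (1984) and G.~Chinta (2002) to V.~Pa\c{s}ol and G.~C.~\c{T}urca\c{s} (2026), need characters of order at least $q^{2/3}$, while ours cover moduli for which every character has order $q^{o(1)}$. It follows that the moduli $q\le Q$ for which a given positive proportion of the twists vanish number $O(Q^{1-c})$. The main tool is a power saving over the Cauchy--Schwarz bound for long bilinear forms with ratios of Gauss sums.
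\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Set-up and motivation}

Let $f$ be a holomorphic cuspidal newform of even weight, with Hecke eigenvalues $\lambda(n)$ normalised so that the centre of the critical strip of
\[
L(s,f,\chi)=\sum_{n\ge1}\frac{\lambda(n)\chi(n)}{n^s}
\]
is $s=1/2$. For $q\not\equiv2\bmod4$, let $\varphi^*(q)$ be the number of primitive characters modulo $q$, and put
\[
\delta_f(q)=\frac1{\varphi^*(q)}\#\{\chi\bmod q\ \text{primitive}:~L(1/2,f,\chi)=0\}.
\]
It is a folklore conjecture that
\begin{equation}\label{eq:conj}
\delta_f(q)\to0,\qquad\text{as } q\to\infty;
\end{equation}
see~\cite{MR} for much finer predictions. When $f$ is attached to an elliptic curve $E/\Q$, it implies that almost no primitive character occurs in the Mordell--Weil group of $E$ over the $q$-th cyclotomic field.

Mollified moments give a positive proportion of non-vanishing for prime $q$, see~\cite{BFKMMS}, and the second moment has been evaluated for composite moduli, see~\cite{BM,MQW,Pas}. However, this method does not lead to a proportion close to $1$.

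The known cases of~\eqref{eq:conj} rest on a theorem of Shimura~\cite{Shim}, by which the central values attached to Galois conjugate characters vanish simultaneously. By averaging over a Galois orbit, Rohrlich~\cite{Roh} has shown that only finitely many twists vanish if the prime factors of $q$ lie in a fixed finite set. For prime $q$, Chinta~\cite{Chi} has proved non-vanishing for all $\chi$ of order at least $q^{7/8+\varepsilon}$. For elliptic curves the exponent has been lowered to $45/52$ by Dasgupta and Khan~\cite{DK} and to $7/10$ by Shekhar, Singh and Singh~\cite{SSS}. For arbitrary moduli, Pa\c{s}ol and \c{T}urca\c{s}~\cite[Theorem~5]{PT} have shown that for any $\eta>0$, any $q\ge q_0(f,\eta)$ and any primitive $\chi$ modulo $q$,
\begin{equation}\label{eq:PT}
\operatorname{ord}\chi>q^{3/4+\eta}\quad\Longrightarrow\quad L(1/2,f,\chi)\ne0.
\end{equation}

These arguments evaluate a first moment over a single orbit, and all of them need the orbit to have at least $q^{2/3}$ elements. For many moduli no such orbit exists. Indeed, there are infinitely many squarefree $q$ for which every character has order at most $(\log q)^{O(\log\log\log q)}$, see~\cite{EPS}.

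Here we prove~\eqref{eq:conj} for classes of moduli in which the orbits may be this small. In particular, we settle it for {\it all\/} smooth moduli and for {\it all\/} squarefree moduli with a growing number of prime factors. We do not prove~\eqref{eq:conj} for every $q$; the remaining moduli are described in Remark~\ref{rem:left}.

\subsection{Summary of the results and methods}

Instead of working with one orbit, we show that conjugate central values are almost uncorrelated as $\chi$ runs over the whole family. We use only conjugates $\chi^a=\chi\rho$ for which $\rho$ lies in a group of order $q^{o(1)}$. The approximate functional equation splits a mollified central value into three parts.

The {\it direct sum\/} leads to questions about small integers and fractions in subgroups of $(\Z/q\Z)^*$. We answer them with the product set argument of Bourgain, Konyagin and Shparlinski~\cite{BKS}. This argument has been applied to subgroups of characters by Munsch and Shparlinski~\cite[Section~4]{MS} and to Galois orbits in~\cite{PT,SSS}.

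The {\it dual sum\/} leads to a bilinear form with ratios of Gauss sums, in which both variables are nearly as large as $q$. We estimate it in Theorem~\ref{thm:bilinear}. Dilation by small primes turns one large singular value of this form into many, and a bound for the trace of a high power shows that there cannot be many. Playing multiplicity against a trace is an idea of Sarnak and Xue~\cite{SX}, see also~\cite{BG}. Traces of powers have been used for bilinear forms with Kloosterman sums by Pascadi~\cite{Pas}.

Between these sums lies a {\it transition range\/}, which, as in~\cite{Sound}, we bound rather than evaluate. For any one of our mollifiers its mean square is only $O(1)$. We make it small by averaging over mollifiers of very different lengths.

\section{Main results}

\subsection{Setting}

Throughout, $f$ is a fixed newform of weight $2\kappa\ge2$, level $N$ and nebentypus $\psi$, and $q\not\equiv2\bmod4$. We write $\omega(n)$ and $\Omega(n)$ for the number of prime factors of $n$ without and with multiplicity. Let $P(q)$ be the largest prime factor of $q$, and let $P_2(q)$ be the largest prime $p$ with $p^2\mid q$, where $P_2(q)=1$ for squarefree $q$.

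\subsection{Non-vanishing for individual moduli}

\begin{thm}\label{thm:main}
For any $\varepsilon>0$ there is $C=C(f,\varepsilon)$ such that $\delta_f(q)\le\varepsilon$ for every $q$ with
\[
\Omega(\varphi(q))\ge C\qquad\text{and}\qquad P_2(q)\le q^{1/C}.
\]
\end{thm}

Since $\Omega(\varphi(q))\ge\Omega(q)-1$, we immediately obtain the following.

\begin{cor}\label{cor:smooth}
We have $\delta_f(q)\to0$ along any sequence of moduli with $P(q)=q^{o(1)}$, and along any sequence of squarefree moduli with $\omega(q)\to\infty$.
\end{cor}

\begin{rem}
We do not assume that $\gcd(q,N)=1$. For the same sequences, Corollary~\ref{cor:smooth} gives the simultaneous non-vanishing of almost all twists of any fixed finite set of newforms of even weight.
\end{rem}

Let $E/\Q$ be an elliptic curve. By modularity and a theorem of Kato~\cite[Corollary~14.3]{Kato}, a character with $L(E,\chi,1)\ne0$ does not occur in $E(\Q(\mu_q))\otimes\C$. Hence we also have the following.

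\begin{cor}
Along the sequences of Corollary~\ref{cor:smooth}, only $o(\varphi^*(q))$ primitive characters modulo $q$ occur in $E(\Q(\mu_q))\otimes\C$.
\end{cor}

\subsection{The exceptional set}

Theorem~\ref{thm:main} and~\eqref{eq:PT} apply in almost complementary situations.

\begin{cor}\label{cor:almostall}
For any $\varepsilon>0$ there is $c=c(f,\varepsilon)>0$ such that $\delta_f(q)\le\varepsilon$ for all but $O(Q^{1-c})$ moduli $q\le Q$.
\end{cor}

\begin{rem}\label{rem:left}
The proof shows that a large modulus which escapes both results is divisible by $\ell^2$, or by two primes congruent to $1$ modulo $\ell$, for some prime $\ell>q^{c}$. A typical case is a product of two primes $p(2p-1)$ with $\Omega(p-1)$ bounded.
\end{rem}

\subsection{Bilinear forms with ratios of Gauss sums}

For a character $\chi$ modulo $q$ and $p^e\,\|\,q$, let $\chi_p$ be its component modulo $p^e$. We put
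\[
g(\chi_p)=p^{-e/2}\sum_{x\bmod p^e}\chi_p(x)\exp(2\pi ix/p^e)
\]
if $\chi_p$ is primitive, and $g(\chi_p)=1$ otherwise. Thus $|g(\chi_p)|=1$.

\begin{thm}\label{thm:bilinear}
Let $0<\eta<1$ be fixed. Let $q=rs$, where $\gcd(r,s)=1$ and $s\ge q^\eta$ is squarefree, and let $\gcd(t,q)=1$. Let $\rho$ be a character modulo $s$ with $\rho_p^2\ne1$ for all $p\mid s$. If $|\alpha_n|,|\beta_n|\le n^{-1/2}$, then
\[
\frac1{\varphi(q)}\sum_{\chi\bmod q}\chi(t)\prod_{p\mid s}\frac{g(\chi_p\rho_p)^2}{g(\chi_p)^2}
\sum_{m,n\le q^{1-\eta}}\alpha_m\overline{\beta_n}\chi(m)\overline\chi(n)\ll q^{-\eta^2/20},
\]
where the implied constant depends only on $\eta$.
\end{thm}

The Cauchy--Schwarz inequality and orthogonality give only $O(\log q)$.

\section{Preliminaries}

\subsection{Notation and conventions}

The symbols $O$ and $\ll$ have their usual meaning. Implied constants may depend on $f$ and on parameters described as fixed. We write $\e(x)=\exp(2\pi ix)$, use $\tau$ for the divisor function, and use $\Av$ for the average over a finite set.

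We put $G=(\Z/q\Z)^*=\prod_{p\mid q}G_p$, and denote its exponent by $\Lambda$ and its character group by $\widehat G$. The image and the kernel of $x\mapsto x^n$ are $G^n$ and $G[n]$. For $n\mid q$ let
\[
U(n)=\{t\in G:~t\equiv1\bmod q/n\},\qquad\text{so that}\quad\#U(n)\le n.
\]
A comparison of local factors shows that $\varphi^*(q)\gg\varphi(q)^2/q$.

\subsection{Hecke eigenvalues and Galois conjugation}

Let $\mu_f$ be the Dirichlet inverse of $\lambda$. By Deligne's theorem the local roots of $f$ have modulus at most $1$. So $|\lambda(n)|,|\mu_f(n)|\le\tau(n)$, and no Euler factor has a zero or a pole at the centre. Together with Rankin--Selberg theory, this gives
\begin{equation}\label{eq:RS}
\sum_{p\le x}\frac{|\lambda(p)|^2}p=\log\log x+O(1).
\end{equation}
We use the following consequence of~\cite[Theorem~1]{Shim}.

\begin{lem}\label{lem:Shimura}
If $\sigma\in\operatorname{Aut}(\C)$ fixes the Fourier coefficients of $f$ and $L(1/2,f,\chi)=0$, then $L(1/2,f,\chi^\sigma)=0$.
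\end{lem}

The next bound is a special case of a result of Harcos~\cite[Theorem~1]{Har}.

\begin{lem}\label{lem:shift}
Let $X,Y\gg1$. Let $F$ be smooth and supported in $[X,2X]\times[Y,2Y]$, with $x^iy^jF^{(i,j)}(x,y)\ll_{i,j}1$. For coprime $l,l'\ge1$, any $h\ne0$ and any fixed $\varepsilon>0$,
\[
\sum_{lm-l'm'=h}\lambda(m)\overline{\lambda(m')}F(lm,l'm')\ll(X+Y)^{1/10}(XY)^{2/5+\varepsilon}.
\]
\end{lem}

\subsection{Root numbers}\label{sec:root}

We call $q$ {\it regular\/} if every prime dividing $\gcd(q,N)$ divides $q$ to a power which is sufficiently large in terms of $f$. Let $q$ be regular, let $N_0$ be the largest divisor of $N$ coprime to $q$, and let $\chi$ be primitive.

At each $p\mid q$ the twist $f\otimes\chi$ has trivial $L$-factor, and its $\varepsilon$-factor is the product of those of $\chi$ and $\chi\psi$. This is immediate for $p\nmid N$, and is~\cite[Proposition~3.8]{JL} for $p\mid N$. Hence $f\otimes\chi$ has conductor $N_0q^2$ and root number
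\begin{equation}\label{eq:root}
W(\chi)=c_0\chi(t_0)\prod_{p\mid q}g(\chi_p)g(\chi_p\psi_p),
\end{equation}
where $|c_0|=1$ and $t_0\in G$ depend only on $f$ and $q$. Note that $\psi_p=1$ if $p\,\|\,q$. We use~\eqref{eq:root} to define $W(\chi)$ for all $\chi\in\widehat G$.

\begin{lem}\label{lem:local}
Let $q$ be regular, $p^e\,\|\,q$ and $1\le j\le e/2$. If the conductor of $\rho_p$ divides $p^j$, then the factor at $p$ of $W(\chi\rho)/W(\chi)$ depends only on $\rho_p$ and the restriction of $\chi$ to $U(p^j)$.
\end{lem}

\begin{proof}
Write $\chi_p(1+p^{e-j}y)=\e(cy/p^j)$. The characters $\chi_p\rho_p$, $\chi_p\psi_p$ and $\chi_p\psi_p\rho_p$ have the same parameter $c$. If $p\mid c$, they are all imprimitive and the factor is $1$. Otherwise, replace $x$ by $x(1+p^{e-j}y)$ in each Gauss sum and average over $y$. Only the terms with $x\equiv-c\bmod p^j$ survive, so the factor is $\rho_p(-c)^2$.
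\end{proof}

\section{Subgroups of residue rings}

\subsection{Small integers in cosets}

The first lemma is a version, for primes, of the product set argument of~\cite[Lemma~4]{BKS} and~\cite[Lemma~4.2]{MS}.

\begin{lem}\label{lem:primes}
Let $0<\gamma<1$ be fixed and $k=\lceil3/\gamma\rceil$. For any subgroup $\cC\subseteq G$ and any $t\in G$,
\[
\sum_{\substack{q^\gamma<p\le q^{1/\gamma}\\ p\in t\cC}}\frac1p\ll[G:\cC]^{-1/k}.
\]
\end{lem}

\begin{proof}
A product of $k$ such primes lies in $t^k\cC$ and in $[q^3,q^{k/\gamma}]$, and has no prime factor up to $q^\gamma$. By the upper bound sieve~\cite[Theorem~2.2]{HR}, for $x\ge q^3$ a reduced class modulo $q$ contains $O(x/(\varphi(q)\log q))$ integers $n\le x$ with no such prime factor. By partial summation, the reciprocals of the distinct products add up to $O(\#\cC/\varphi(q))$. Each product arises at most $k!$ times.
\end{proof}

\begin{lem}\label{lem:pairs}
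Let $0<\gamma,\theta<1$ and $t\in G$. Consider the pairs of distinct integers $n,n'\le q^{1-\theta}$ which are coprime to $q$, have no prime factor up to $q^\gamma$, and satisfy $n\equiv tn'\bmod q$. Summing over these pairs, we have
\[
\sum(nn')^{-1/2}\ll\left(q^{-\gamma/2}+q^{-\theta}\right)(\log q)^3.
\]
\end{lem}

\begin{proof}
Write $n=n_0n_1$ and $n'=n_0n_2$ with $\gcd(n_1,n_2)=1$. Then $n_1n_2>q^\gamma$. The determinant of two different pairs $(n_1,n_2)$ is a non-zero multiple of $q$. So in a dyadic box of sides $N_1,N_2$ the fractions $n_1/n_2\ll N_1/N_2$ are $\gg q/N_2^2$ apart, and there are $O(1+N_1N_2/q)$ of them, as in~\cite[Lemma~2]{CG}. We now sum over the boxes and over $n_0$.
\end{proof}

\subsection{A small subgroup of large exponent}

\begin{lem}\label{lem:select}
Let $q$ run through a sequence with $\Omega(\varphi(q))\to\infty$ and $P_2(q)=q^{o(1)}$. Along a subsequence, there are prime powers $K=\ell^i\mid\Lambda$ with $K\to\infty$ and with the following properties. Put
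\[
d=\Lambda/K,\qquad H=G^d=\prod_{p\mid q}H_p,\qquad\cP=\{p\mid q:~H_p\ne1\}.
\]
Then each $H_p$ is a cyclic $\ell$-group, and
\begin{enumerate}
\item[(i)] $\#H=q^{o(1)}$, and so $K=q^{o(1)}$;
\item[(ii)] $\sum_{p\in\cP}(\log p)/\#H_p=o(\log q)$;
\item[(iii)] $\sum_{p\in\cP}1/p\ll1$;
\item[(iv)] the product of the $p^e\,\|\,q$ with $p\in\cP\setminus\{\ell\}$ and $e\ge2$ is $q^{o(1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q^\sharp$ be the product of all $p^e\,\|\,q$ with $e\ge2$. For $\ell^v\,\|\,\Lambda$ put $m_\ell=\ell^{\lceil v/2\rceil}$. We first find $\ell\mid\Lambda$ with $m_\ell\to\infty$, $m_\ell\gg\log\omega(q)$ and
\begin{equation}\label{eq:ell}
\frac{\log\#G[\ell]}v+\sum_{\substack{p^e\|q^\sharp\\ p\equiv1\bmod m_\ell}}\log p^e=o(\log q).
\end{equation}
We use throughout that $\prod_\ell\#G[\ell]\le q$.

Suppose that $q^\sharp\ge q^c$ for a fixed $c>0$. Give each prime $\ell\mid q^\sharp$ the weight $\log m_\ell$. If $\ell^e\,\|\,q^\sharp$ then $v\ge\max\{1,e-2\}$, so $m_\ell^4\ge\ell^e$ and the total weight is $\gg\log q$. The primes with $m_\ell\le\sqrt{\log q}$ have total weight $o(\log q)$. The weighted sum of the left side of~\eqref{eq:ell} is at most
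\[
\sum_{\ell\mid q^\sharp}\log\ell\,\log\#G[\ell]+\sum_{p^e\|q^\sharp}\log p\,\log p^e\le2\log P_2(q)\log q.
\]
Hence~\eqref{eq:ell} holds for some $\ell$ with $m_\ell>\sqrt{\log q}$.

Otherwise we may assume that $q^\sharp=q^{o(1)}$, so the sum in~\eqref{eq:ell} is harmless. Let $w=\omega(\Lambda)$, and let $v_0$ be the largest exponent in the factorisation of $\Lambda$. Since $p-1\mid\Lambda$ for $p\mid q$, we have
\[
\omega(q)\le(v_0+1)^w\qquad\text{and}\qquad\Omega(\varphi(q))\le\omega(q)(v_0w+1).
\]
So $\max\{v_0,w\}\to\infty$. If $v_0>w$, we take $\ell$ with $v=v_0$. If $w\ge v_0$, one of the $\lceil w/2\rceil$ largest primes dividing $\Lambda$ has $\#G[\ell]\le q^{2/w}$, and it satisfies $\ell\gg w\log w$. In both cases $\ell$ is as required.

We may assume that either $v$ is bounded, in which case we take $i=1$, or $v\to\infty$, in which case we take $i\in[\sqrt v,2\sqrt v]$. If $\ell^{v_p}$ exactly divides the exponent of $G_p$, then $H_p$ is cyclic of order $\ell^{\max\{0,v_p-v+i\}}$. So every $p\in\cP\setminus\{\ell\}$ satisfies $p\equiv1\bmod m_\ell$. This gives~(iv), and it gives~(iii) because $\sum_{j\le\omega(q)}1/(jm_\ell)\ll1$.

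If $v$ is bounded, then $\ell\to\infty$ and $H\subseteq G[\ell]$, which gives~(i) and~(ii). If $v\to\infty$, then $\#H_p\le(\#G_p)^{i/(v-i)}$, which gives~(i). Moreover, for each $p$ the sum of $1/\#H_p$ over the $i$ with $H_p\ne1$ is at most $1$. Hence some admissible $i$ satisfies~(ii).
\end{proof}

\section{Proof of the bound on bilinear forms}

\subsection{A cyclic character sum}

Let $n\ge4$ be a fixed even integer and let $a_1,\ldots,a_n\in\F_p$, with indices read modulo $n$. We call an index $j$ {\it isolated\/} if
\[
a_{j+1}+\cdots+a_{j+i}\ne0\quad\text{and}\quad a_j+\cdots+a_{j-i+1}\ne0,\qquad1\le i\le n-1.
\]
The sum of all $n$ terms is allowed to vanish.

\begin{lem}\label{lem:cyclic}
Let $\rho$ be a character modulo $p$ with $\rho^2\ne1$. Put $\rho_j=\rho$ for odd $j$ and $\rho_j=\overline\rho$ for even $j$. If some index is isolated, then
\[
\sum_{x_1,\ldots,x_n\in\F_p}\ \prod_{j=1}^n\rho_j(x_j+a_j)\rho_j(x_{j+1})\overline{\rho_j}(x_j+a_j-x_{j+1})\ll p^{n/2}.
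\]
\end{lem}

\begin{proof}
We follow the pattern of the non-resonance theorems for hyperplane arrangements, see~\cite{CDO}. We may assume that the index $1$ is isolated. Consider the hyperplanes
\[
A_j:\ x_j+a_j=0,\qquad B_j:\ x_{j+1}=0,\qquad C_j:\ x_{j+1}=x_j+a_j.
\]
Let $U\subseteq\A^n$ be their complement, let $\cL$ be the Kummer sheaf on $U$ whose trace function is the summand, and let $\cF$ be its extension by zero to $X=(\PP^1)^n$. Cohomology is taken over $\overline\F_p$. The total dimension of $H_c^*(U,\cL)$ is bounded in terms of $n$ by~\cite[Theorem~12]{Katz}, and $H^i_c(U,\cL)$ has weights at most $i$ by~\cite[Th\'eor\`eme~3.3.1]{Del}. By the trace formula, it suffices to prove that
\begin{equation}\label{eq:vanish}
H^i(X,\cF)=0\qquad\text{for } i>n.
\end{equation}

{\it Step 1.} Let $D$ be the closure of $A_1\cup B_1$ in $X$, and let $\iota:X\setminus D\to X$ be the inclusion. We claim that $R\iota_*\iota^*\cF$ has zero stalk at every $x\in D$.

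Start from the variable $x_1$ if $x$ lies on the closure of $A_1$, and from $x_2$ otherwise. Let $I$ be the set of variables joined to it by a chain of equations $C_j$ which hold at $x$. These variables are finite at $x$. A form $x_j+a_j-x_{j+1}$ with exactly one variable in $I$ is, near $x$, either a unit or a unit times the other variable. Hence, \'etale locally at $x$, the sheaf $\cF$ is the exterior product of a sheaf in the variables of $I$ and a sheaf in the other variables.

If two of the equations $A_1,B_1,C_1$ hold at $x$, then so does the third. So near $x$ the divisor $D$ involves only variables of $I$. Moreover, each variable of $I$ is reached either forwards from $x_2=0$ or backwards from $x_1=-a_1$, and then, respectively,
\[
x_j=a_2+\cdots+a_{j-1}\qquad\text{or}\qquad x_j=-(a_j+\cdots+a_n+a_1).
\]
Since $1$ is isolated, no $A_j$ or $B_j$ with $j\ne1$ both involves a variable of $I$ and passes through $x$. This leaves three cases.
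\begin{itemize}
\item Exactly one of $A_1,B_1,C_1$ holds. Its equation and those of the $C_j$ which join $I$ form a system of coordinates. So we can split off a factor $\A^1$, on which the sheaf is homogeneous with character $\rho$.
\item All of $A_1,B_1,C_1$ hold, but some $C_j$ fails. In the same way we split off a factor $\A^2$ with three concurrent lines. The character is $\rho\rho\overline\rho=\rho$.
\item All of $A_1,B_1,C_1,\ldots,C_n$ hold. The sheaf defined on $\A^n$ by these hyperplanes is homogeneous about $x$, with character $\rho^2\prod_j\overline{\rho_j}=\rho^2$.
\end{itemize}
In each case $D$ comes from a cone in the factor described, and the sheaf on this factor transforms under scaling by a non-trivial Kummer sheaf. The same is then true of its image under $R\iota_*\iota^*$. The stalk of such a complex at the fixed point of the scaling is zero. The claim follows from the K\"unneth formula~\cite[Section~4.2.7]{BBD}.

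{\it Step 2.} By Step~1 we have $\cF=R\iota_*\iota^*\cF$. If $\pi$ is the projection to $(x_1,x_2)$, this gives
\[
H^i(X,\cF)=H^i(Y,R\pi_*\cF),\qquad Y=(\PP^1\setminus\{-a_1\})\times(\PP^1\setminus\{0\}).
\]
The surface $Y$ is affine. Recall that a complex lies in ${}^pD^{\le m}$ if its $i$-th cohomology sheaf has support of dimension at most $m-i$ for all $i$. By Artin's theorem~\cite[Th\'eor\`eme~4.1.1]{BBD}, we obtain~\eqref{eq:vanish} once we know that $R\pi_*\cF=R\pi_!\cF$ lies in ${}^pD^{\le n}$.

We compute this complex on $\A^2$ by summing over $x_3,\ldots,x_n$ in turn, with $x_2$ as a parameter. We begin with a sheaf in the variables $(x_2,x_3)$, which lies in ${}^pD^{\le2}$. We then apply translations, tensor products with sheaves, and $n-2$ additive $!$-convolutions with non-trivial Kummer sheaves. The first two operations preserve ${}^pD^{\le m}$. The relative Fourier transform is exact for the perverse $t$-structure, and turns such a convolution into a tensor product with a sheaf followed by the shift $[-1]$, see~\cite[Sections~1.2--1.4]{Lau}. So each convolution maps ${}^pD^{\le m}$ to ${}^pD^{\le m+1}$. We end in ${}^pD^{\le n}$, which is preserved by extension by zero.
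\end{proof}

\subsection{Local operators}

Let $\rho$ be a character modulo $p$ with $\rho^2\ne1$. On $L^2(\F_p)$, let $\sE(a)$ be multiplication by $\e(am/p)$. Let $\sK_p$ be the operator with matrix
\[
\sK_p(m',m)=\frac1{p-1}\sum_{\chi\bmod p}\frac{g(\chi\rho)^2}{g(\chi)^2}\chi(m)\overline\chi(m').
\]
It is unitary on $L^2(\F_p^*)$ and annihilates the functions supported at $0$.

\begin{lem}\label{lem:trace}
We have $\sK_p(m',m)\ll p^{-1/2}$. If $a_1,\ldots,a_n$ have an isolated index, then
\[
\Tr\left(\sE(a_1)\sK_p\sE(a_2)\sK_p^*\cdots\sE(a_{n-1})\sK_p\sE(a_n)\sK_p^*\right)\ll1.
\]
\end{lem}

\begin{proof}
For $\chi\ne1,\overline\rho$, the formula for Jacobi sums gives
\[
\frac{g(\chi\rho)}{g(\chi)}=\frac{g(\rho)}{\sqrt p}\sum_{x\in\F_p}\overline\chi(x)\overline\rho(1-x).
\]
Hence, for $mm'\ne0$,
\[
\sK_p(m',m)=\frac{g(\rho)^2}p\sum_{xy=m/m'}\overline\rho((1-x)(1-y))+O(1/p).
\]
The argument of $\overline\rho$ has a simple pole at $x=0$, so the first claim follows from the Weil bound.

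Put $\widehat F(x)=p^{-1/2}\sum_mF(m)\e(mx/p)$. Let $\sR$ multiply $F$ by $\rho$, and let $\widehat\sR$ multiply $\widehat F$ by $\rho$. For $\chi\ne1$ the transform of $\overline\chi$ is $g(\overline\chi)\chi$. So, for $\chi\ne1,\overline\rho$,
\[
\sR\widehat\sR\,\overline\chi=\rho(-1)\frac{g(\chi\rho)}{g(\chi)}\overline\chi.
\]
Thus $\sK_p-\sR\sT$ has rank at most $3$, where $\sT=\widehat\sR\sR\widehat\sR$. Also, $\sR^*\sE(a)\sR-\sE(a)$ has rank $1$. All these operators have bounded norm, so replacing $\sK_p$ by $\sT$ changes the trace by $O(1)$.

On the Fourier side, $\sE(a)$ is translation by $a$, and $\sT$ has the kernel $g(\rho)p^{-1/2}\rho(x)\rho(y)\overline\rho(x-y)$. Up to a factor of modulus $1$, the new trace is therefore $p^{-n/2}$ times the sum of Lemma~\ref{lem:cyclic}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bilinear}}

We may assume that $q$ is large and that $\alpha$ and $\beta$ are supported on integers up to $q^{1-\eta}$ which are coprime to $q$. The sum to be estimated is $\langle\sK\alpha,\beta\rangle$, where $\sK$ is the operator on $L^2(\Z/q\Z)$ with matrix
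\[
\sK(m',m)=\mathbf 1_{m'\equiv tm\bmod r}\prod_{p\mid s}\sK_p(m',tm),\qquad m,m'\in G,
\]
and with all other entries zero. Put
\[
k=\lceil3/\eta\rceil,\qquad n=2k,\qquad T=\lfloor q^{\eta/2}/10\rfloor.
\]
Let $\sP$ be multiplication by $|T^{-1}\sum_{j=1}^T\e(jm/q)|^2$. This function is at least $1/2$ for $1\le m\le q^{1-\eta/2}$. Finally, put $\sB=\sP^{1/2}\sK\sP^{1/2}$.

{\it Step 1.} We show that
\begin{equation}\label{eq:trace}
\Tr(\sB\sB^*)^k\le rq^{o(1)}.
\end{equation}
Let $a_1,\ldots,a_n$ be independent random variables, each of which is the difference of two independent uniform elements of $\{1,\ldots,T\}$. The left side of~\eqref{eq:trace} equals $\Tr(\sP\sK\sP\sK^*)^k$. So it is the expected trace of the word in which the $j$-th copy of $\sP$ is replaced by multiplication by $\e(a_jm/q)$.

This trace factors by the Chinese remainder theorem, and the factor modulo $r$ is at most $r$ in absolute value. The factor at $p\mid s$ is as in Lemma~\ref{lem:trace}, with each $a_j$ multiplied by a unit which depends only on $p$, $q$, $t$ and $j$. Call $p$ {\it bad\/} if these rescaled parameters have no isolated index. The factor at $p$ is at most $p$ if $p$ is bad, and $O(1)$ otherwise. Hence
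\begin{equation}\label{eq:bad}
\Tr(\sB\sB^*)^k\le rq^{o(1)}\sum_{b\mid s}b\,\Pr(\text{all } p\mid b\text{ are bad}).
\end{equation}

Let $p$ be bad. Join two distinct indices $j$ and $j'$ if the rescaled parameters with indices $j+1,\ldots,j'$ add up to zero. Every vertex of this graph lies on an edge, so the graph contains a forest with at least $n/2$ edges. The linear forms attached to a forest are independent, as one sees by taking differences of consecutive coefficients. So $(a_1,\ldots,a_n)$ lies in one of $O(1)$ subspaces of $\F_p^n$ of codimension at least $n/2$. On such a subspace, at least $n/2$ coordinates are determined by the preceding ones.

Choose one such subspace for each $p\mid b$, which can be done in $q^{o(1)}$ ways. Then $a_j$ is determined modulo some $b_j\mid b$ by $a_1,\ldots,a_{j-1}$, and $b_1\cdots b_n\ge b^{n/2}$. Since $T\ge q^{\eta/3}$, the probability of this event is at most
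\[
\prod_{j=1}^n\left(\frac1{b_j}+\frac1T\right)\le2^n\prod_{j=1}^nb_j^{-\eta/3}\le\frac{2^n}b.
\]
Substituting in~\eqref{eq:bad}, we obtain~\eqref{eq:trace}.

{\it Step 2.} At the cost of a factor $O((\log q)^2)$, we may assume that $\alpha$ and $\beta$ are supported in $[M_1,2M_1)$ and $[M_2,2M_2)$. Put $M=\min\{M_1,M_2\}$ and $M'=\max\{M_1,M_2\}$. If $M\le r$, the first bound of Lemma~\ref{lem:trace} gives
\[
|\langle\sK\alpha,\beta\rangle|\le q^{o(1)}\frac{M(M'/r+1)}{\sqrt{sMM'}}
\le q^{o(1)}\left(\sqrt{M'/q}+s^{-1/2}\right)\le q^{-\eta/2+o(1)}.
\]

Now let $M>r$. For a reduced class $c$ modulo $r$, let $\alpha^c$ and $\beta^c$ be the restrictions of $\alpha$ and $\beta$ to the classes $c$ and $tc$. Then
\[
\|\alpha^c\|^2,\|\beta^c\|^2\le\frac2r,\qquad
\langle\sK\alpha,\beta\rangle=\frac1r\sum_c\xi_c,\quad\text{where}\quad\xi_c=r\langle\sK\alpha^c,\beta^c\rangle.
\]
Let $\cS$ be the set of primes in $[q^{\eta/2}/2,q^{\eta/2}]$ which do not divide $q$. For $\ell\in\cS$, the dilation $(\sD_\ell F)(\ell m)=F(m)$ is unitary and commutes with $\sK$. The vectors
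\[
x_{c,\ell}=\sqrt r\,\sP^{-1/2}\sD_\ell\alpha^c,\qquad y_{c,\ell}=\sqrt r\,\sP^{-1/2}\sD_\ell\beta^c
\]
are supported in $[1,q^{1-\eta/2}]$, have norm $O(1)$, and satisfy
\[
\langle\sB x_{c,\ell},y_{c,\ell}\rangle=\xi_c.
\]

An integer up to $q$ has $O(1)$ prime factors in $\cS$, so it lies in the support of $O(1)$ of these vectors. Hence the matrices $\mathsf X$ and $\mathsf Y$ with columns $x_{c,\ell}$ and $y_{c,\ell}$ have operator norm $O(1)$. The $2k$-norm of the diagonal of a matrix is at most its Schatten $2k$-norm. Applying this to $\mathsf Y^*\sB\mathsf X$ and using~\eqref{eq:trace}, we get
\[
\#\cS\sum_c|\xi_c|^{2k}\ll\Tr(\sB\sB^*)^k\le rq^{o(1)}.
\]
By the H\"older inequality, $|\langle\sK\alpha,\beta\rangle|\le q^{-\eta/(4k)+o(1)}$. Since $k\le4/\eta$, the theorem follows.

\section{Proofs of the results on non-vanishing}

\subsection{Mollifiers}\label{sec:moll}

Until Section~\ref{sec:proof} we assume that $q$ is regular. Put $\fq=q\sqrt{N_0}/(2\pi)$ and
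\[
V(y)=\frac1{\Gamma(\kappa)}\int_y^\infty e^{-x}x^{\kappa-1}dx
=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(\kappa+z)}{\Gamma(\kappa)}y^{-z}\frac{dz}z.
\]
For primitive $\chi$ and real $x$, the approximate functional equation~\cite[Theorem~5.3]{IK} reads
\[
L(1/2,f,\chi)=S(x,\chi)+W(\chi)\overline{S(-x,\chi)},
\]
where
\[
S(x,\chi)=\sum_{m\ge1}\frac{\lambda(m)\chi(m)}{\sqrt m}V\left(\frac m{\fq e^x}\right).
\]
Fix a smooth $\Phi\ge0$ which is supported in $[3,4]$ and has integral $1$. For $u=\theta\log q$ with $0<\theta<1/1000$, put
\begin{align*}
A_u(\chi)&=\int\Phi(y)S(-uy,\chi)\,dy,\\
B_u(\chi)&=\int\Phi(y)\left(S(uy,\chi)-S(-uy,\chi)\right)dy.
\end{align*}
Then
\begin{equation}\label{eq:split}
L(1/2,f,\chi)=A_u(\chi)+W(\chi)\overline{A_u(\chi)}+B_u(\chi).
\end{equation}
Let $\widetilde\Phi(z)=\int\Phi(y)e^{zy}dy$. The weights of $\lambda(m)\chi(m)m^{-1/2}$ in $A_u$ and $B_u$ have the form
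\begin{equation}\label{eq:Mellin}
\frac1{2\pi i}\int_{(1)}\phi(z)(\fq/m)^z\,dz,
\end{equation}
where $\phi$ is, respectively,
\[
\phi^A_u(z)=\frac{\Gamma(\kappa+z)}{\Gamma(\kappa)}\frac{\widetilde\Phi(-uz)}z,\qquad
\phi^B_u(z)=\frac{\Gamma(\kappa+z)}{\Gamma(\kappa)}\frac{\widetilde\Phi(uz)-\widetilde\Phi(-uz)}z.
\]
For fixed $\theta$, the terms with $m>q^{1-2\theta}$ in $A_u$ and those with $m>q^{1+5\theta}$ in $B_u$ contribute less than any power of $q^{-1}$, even in absolute value. We remove and restore them without comment.

Fix a smooth real $\Psi$ which is supported in $[-1,1]$ and has $\Psi(0)=1$. Our mollifier is
\[
M_u(\chi)=\sum_{l\le q^\theta}\frac{\mu_f(l)\chi(l)}{\sqrt l}\Psi\left(\frac{\log l}u\right).
\]
As is usual for smooth sieve weights, see~\cite[Appendix~D]{GT}, we apply Fourier inversion to $e^x\Psi(x)$ and write
\begin{equation}\label{eq:Psi}
\Psi\left(\frac{\log l}u\right)=\int_\R\widehat\Psi(\xi)l^{-(1+i\xi)/u}d\xi
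\end{equation}
with a rapidly decreasing function $\widehat\Psi$.

By~\eqref{eq:Mellin} and~\eqref{eq:Psi}, the coefficients of $A_uM_u$ and $B_uM_u$ are integrals of the multiplicative functions
\[
r_{z,w}(n)=n^{-1/2}\sum_{ml=n}\lambda(m)m^{-z}\mu_f(l)l^{-w}.
\]
Let $L_p(z,X)=\sum_{j\ge0}\lambda(p^j)(Xp^{-1/2-z})^j$ for $|X|=1$. Then the $r_{z,w}(p^j)$ are the Fourier coefficients of $L_p(z,X)/L_p(w,X)$. Put $\Delta_p=|p^{-z}-p^{-w}|$. If $\re z,\re w\ge-\min\{1/4,1/\log p\}$, this ratio is $1+O(\Delta_p/\sqrt p)$, and so
\begin{equation}\label{eq:Euler}
\sum_{j\ge1}|r_{z,w}(p^j)|^2\ll\frac{\Delta_p^2}p,\qquad
\sum_{j\ge1}|r_{z,w}(p^j)|^2=\frac{|\lambda(p)|^2\Delta_p^2}p+O(p^{-2}).
\end{equation}

\subsection{The transition range}

\begin{lem}\label{lem:window}
Let $J\ge4$ be fixed, and let $u_j=4^{-J-j}\log q$. Then, as $q\to\infty$,
\[
\frac1{\varphi^*(q)}\sum_{\chi\ \mathrm{primitive}}\Bigl|\frac1J\sum_{j=1}^JB_{u_j}(\chi)M_{u_j}(\chi)\Bigr|^2\ll\frac1J+o(1),
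\]
where the implied constant does not depend on $J$.
\end{lem}

\begin{proof}
Put $\theta=4^{-J-1}$, and let $b_j(m)$ be the weight~\eqref{eq:Mellin} in $B_{u_j}$. The inner average is $\sum_n\fc(n)\chi(n)$, where for all $n\ge1$ we put
\[
\fc(n)=\frac1{J\sqrt n}\sum_{j=1}^J\sum_{ml=n}\lambda(m)b_j(m)\mu_f(l)\Psi\left(\frac{\log l}{u_j}\right).
\]
We expand each primitive $\chi$ in additive characters, and then extend the sum to all $\chi$ by positivity. This gives
\[
\sum_{\chi\ \mathrm{primitive}}\Bigl|\sum_n\fc(n)\chi(n)\Bigr|^2\le\frac{\varphi(q)}q\sum_{h\in\Z}c_q(h)\sum_n\fc(n+h)\overline{\fc(n)},
\]
where $c_q(h)$ is the Ramanujan sum.

Let $h\ne0$. We have $y^\nu b_j^{(\nu)}(y)\ll_\nu\min\{1,yq^{4\theta-1}\}$ for $\nu\ge0$, and
\[
y^{-1/10}\min\{1,yq^{4\theta-1}\}\le q^{(4\theta-1)/10}.
\]
We fix $l,l'\le q^\theta$, remove their common factor, and apply Lemma~\ref{lem:shift} after a smooth dyadic partition in $m$ and $m'$. This gives
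\[
\sum_n\fc(n+h)\overline{\fc(n)}\ll q^{-1/10+4\theta+o(1)}.
\]
Only $|h|\le q^{1+6\theta}$ matters, and $|c_q(h)|\le\gcd(h,q)$. So the terms with $h\ne0$ contribute at most $q^{9/10+10\theta+o(1)}=o(\varphi^*(q))$. Since $\varphi(q)^2/q\ll\varphi^*(q)$, it remains to prove that $\sum_n|\fc(n)|^2\ll1/J$.

Write $n=n_1n_2$, where the prime factors of $n_1$ are at most $e^{u_1}$ and those of $n_2$ are larger. Then $l\mid n_1$, and so $\fc(n)=\lambda(n_2)n_2^{-1/2}F_{n_1}(\log n_2)$, where
\begin{align*}
F_{n_1}(x)&=\frac1{2\pi i}\int_{(0)}\fq^ze^{-zx}R_{n_1}(z)\,dz,\\
R_{n_1}(z)&=\frac1J\sum_{j=1}^J\phi^B_{u_j}(z)\int_\R\widehat\Psi(\xi)\,r_{z,(1+i\xi)/u_j}(n_1)\,d\xi.
\end{align*}

Let $-1/u_1\le\re z\le0$ and $w=(1+i\xi)/u_j$, and put $T=2+u_j|z|+|\xi|$. For $p\le e^{u_j}$ we have $\Delta_p\ll\min\{1,T(\log p)/u_j\}$. For $e^{u_j}<p\le e^{u_1}$ we have
\[
\Delta_p^2\le1+O\left((\log p)/u_1+p^{-1/u_j}\right).
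\]
So~\eqref{eq:Euler} and~\eqref{eq:RS} give $\sum_{n_1}|r_{z,w}(n_1)|^2\ll T^{O(1)}u_1/u_j$. Also, $\phi^B_{u_j}(z)\ll_\nu u_j(1+u_j|z|)^{-\nu}$ for every $\nu$. By the Minkowski inequality,
\begin{equation}\label{eq:R}
\Bigl(\sum_{n_1}|R_{n_1}(z)|^2\Bigr)^{1/2}\ll\frac1J\sum_{j=1}^J\frac{\sqrt{u_1u_j}}{(1+u_j|z|)^3}.
\end{equation}

For $n_2=1$ we move the contour to $\re z=-1/u_1$, and~\eqref{eq:R} gives
\[
\Bigl(\sum_{n_1}|F_{n_1}(0)|^2\Bigr)^{1/2}\ll e^{-1/\theta}2^J\ll\frac1J.
\]
If $n_2>1$, then $\log n_2>u_1$. For $x\ge u_1$, Shiu's bound~\cite[Theorem~1]{Shiu} and~\eqref{eq:RS} give
\[
\sum_{x<\log n_2\le x+1}\frac{|\lambda(n_2)|^2}{n_2}\ll\frac1x\exp\Bigl(\sum_{u_1<\log p\le x+1}\frac{|\lambda(p)|^2}p\Bigr)\ll\frac1{u_1}.
\]
On a unit interval we have $\sup|F|^2\ll\int(|F|^2+|F'|^2)$. By the Plancherel formula and~\eqref{eq:R}, the terms with $n_2>1$ therefore contribute
\begin{align*}
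&\ll\frac1{u_1}\int_\R(1+t^2)\sum_{n_1}|R_{n_1}(it)|^2dt\\
&\ll\frac1{J^2}\int_\R\Bigl(\sum_{j=1}^J\frac{\sqrt{u_j}}{(1+u_j|t|)^2}\Bigr)^2dt
\ll\frac1{J^2}\sum_{j,j'\le J}2^{-|j-j'|}\ll\frac1J.\qedhere
\end{align*}
\end{proof}

\subsection{Distribution of the coefficients in cosets}

We now fix $\theta$ and write $A=A_u$ and $M=M_u$. Collecting terms according to $n=ml$ and $y=l/m$, we write
\[
A(\chi)M(\chi)=\sum_n\fa(n)\chi(n),\qquad\overline{A(\chi)}M(\chi)=\sum_y\fb(y)\chi(y).
\]
Here $m$ and $l$ are coprime to $q$, and $y$ is a positive rational number. Note that $\fa(1)=1+o(1)$.

\begin{lem}\label{lem:spread}
We have $\sum_n|\fa(n)|^2\ll1$ and $\sum_y|\fb(y)|^2\ll1$. Uniformly for $0<\gamma<1$, the integers $n$ with a prime factor up to $q^\gamma$ contribute $O(\gamma^2)$ to the first sum. If $\cC\subseteq G$ is a subgroup, then
\[
\max_{t\in G}\Bigl(\sum_{\substack{n>1\\ n\in t\cC}}|\fa(n)|^2+\sum_{y\in t\cC}|\fb(y)|^2\Bigr)\to0,\qquad\text{as } [G:\cC]\to\infty.
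\]
\end{lem}

\begin{proof}
We use~\eqref{eq:Mellin} on the line $\re z=1/\log q$, and~\eqref{eq:Psi} with $w=(1+i\xi)/u$. Put $T=2+(|z|+|w|)\log q$. Then $\fa$ is an integral of the functions $r_{z,w}$. Likewise, $\fb$ is an integral of the functions of $y$ whose local factors are the Fourier coefficients of $\overline{L_p(z,X)}/L_p(w,X)$. In both cases, every fixed power of $T$ has bounded integral against the absolute value of the measure. By the Minkowski inequality, it suffices to treat the integrands, and we may lose a factor $T^{O(1)}$.

The two local functions have the same modulus, so the two integrands have the same sum of squares. We have
\[
\Delta_p\ll\min\left\{\frac{T\log p}{\log q},\ p^{-1/\log q}\right\},
\]
so by~\eqref{eq:Euler} this sum is $T^{O(1)}$. After normalisation, the squared modulus of either integrand is the law of a random number $y=\prod_{p\nmid q}p^{e_p}$ with independent exponents $e_p$.

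Let $I=(q^\gamma,q^{1/\gamma}]$. For the first integrand, $\Pr(e_p\ne0)\ll\Delta_p^2/p$. The sum of these probabilities over $p\notin I$ is $O(T^2\gamma^2)$. This proves the second claim, and it also bounds the probability that $y>1$ has no prime factor in $I$. For the second integrand,
\[
\Pr(e_p=-1)=|\lambda(p)|^2p^{-1-2/\log q}+O(p^{-3/2}).
\]
By~\eqref{eq:RS}, the probability that $e_p=0$ for all $p\in I$ is $O(\gamma^{1/8})$ for large $q$.

Now fix $\gamma$. In both cases, for $p\in I$ we have
\[
\Pr(e_p=0)\ge\frac12,\qquad\Pr(e_p=\pm1)\ll\frac1p,\qquad\Pr(|e_p|\ge2)\ll\frac1{p^2}.
\]
By independence, the probability that $y\in t\cC$ and $e_p\ne0$ for some $p\in I$ is
\[
\ll q^{-\gamma}+\sum_{\pm}\sum_{\substack{p\in I\\ p\nmid q}}\frac1p\Pr(yp^{\pm1}\in t\cC)
\ll q^{-\gamma}+\max_{t'\in G}\sum_{p\in I\cap t'\cC}\frac1p.
\]
This tends to $0$ by Lemma~\ref{lem:primes}. It remains to let $\gamma\to0$.
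\end{proof}

\subsection{Correlations of Galois conjugates}\label{sec:conj}

Let $q$ run through a sequence of regular moduli for which the conclusion of Lemma~\ref{lem:select} holds. We keep the notation $K=\ell^i$, $d$, $H$ and $\cP$ of that lemma.

Choose $m_0$ such that $\Q(\mu_{m_0})$ contains the maximal abelian subfield of the coefficient field of $f$. Consider the group
\[
\Sigma=\{a\in(\Z/\Lambda\Z)^*:~a\equiv1\bmod d,\ a\equiv1\bmod\gcd(m_0,\Lambda)\}.
\]
We have $\#\Sigma\ge\varphi(K)/m_0\gg K$. By Lemma~\ref{lem:Shimura}, the set of primitive $\chi$ with $L(1/2,f,\chi)=0$ is stable under $\chi\mapsto\chi^a$ for $a\in\Sigma$.

By Lemma~\ref{lem:select}(ii), we can let $R\to\infty$ so slowly that
\begin{equation}\label{eq:slow}
R=o(K)\qquad\text{and}\qquad R\sum_{p\in\cP}\frac{\log p}{\#H_p}=o(\log q).
\end{equation}
We call $a=1+cd\in\Sigma$ {\it generic\/} if $\gcd(c,K)\le R$. At most $K/R=o(\#\Sigma)$ elements are not generic. For generic $a$,
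\begin{equation}\label{eq:index}
[G:G[a-1]]=\#G^{a-1}\ge K/R\to\infty.
\end{equation}

Let $q_0=q^{o(1)}$ be the product of the primes $p\mid q$ with $p\notin\cP$ and $p\le\sqrt{\log q}$. Put
\[
\cX=\{\chi\in\widehat G:~\chi_p\text{ is primitive for all } p\mid q_0\}.
\]
By Lemma~\ref{lem:select}(iii), the reciprocals of the other primes dividing $q$ have a bounded sum. Hence $\#\cX\ll\varphi^*(q)$.

Membership in $\cX$ depends only on the restriction of $\chi$ to $U(q_0)$. So $\Av_{\chi\in\cX}\chi(t)=0$ for $t\notin U(q_0)$. In particular, for large $q$ and any coefficients supported on integers coprime to $q$,
\begin{equation}\label{eq:orth}
\Av_{\chi\in\cX}\Bigl|\sum_{n\le q^{1-\theta}}\alpha_n\chi(n)\Bigr|^2=\sum_{n\le q^{1-\theta}}|\alpha_n|^2.
\end{equation}
No prime of $\cP$ divides $q_0$. Therefore $H\cap U(q_0)=1$, and $\chi^d$ is uniformly distributed in $\widehat G^d$ as $\chi$ runs over $\cX$.

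Let $\nu(\chi)$ be the product of the $p\in\cP$ for which $\chi_p^d$ has order at most $2R$. A cyclic $\ell$-group has at most $2R$ elements of such order. So $\Av_{\chi\in\cX}\log\nu(\chi)=o(\log q)$ by~\eqref{eq:slow}. Thus, for some $\varepsilon_q\to0$, the set
\[
\cY=\{\chi\in\cX:~\nu(\chi)\le q^{\varepsilon_q}\}
\]
satisfies $\#(\cX\setminus\cY)=o(\varphi^*(q))$. Both $\cX$ and $\cY$ are stable under $\Sigma$.

\begin{lem}\label{lem:direct}
Let $D=AM-1$. Then $\Av_{\chi\in\cX}|D(\chi)|^2\ll1$, and uniformly for generic $a$,
\[
\Av_{\chi\in\cX}D(\chi^a)\overline{D(\chi)}=o(1).
\]
\end{lem}

\begin{proof}
The first bound follows from~\eqref{eq:orth} and Lemma~\ref{lem:spread}. Fix $\gamma>0$. By the same results, at the cost of $O(\gamma)+o(1)$ we may replace $D$ by the sum of $\fa(n)\chi(n)$ over the integers $1<n\le q^{1-\theta}$ with no prime factor up to $q^\gamma$. The average is then at most
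\[
\sum_{n^a/n'\in U(q_0)}|\fa(n)\fa(n')|
\]
in absolute value.

We have $n^{a-1}\in H$. If $n=n'$, the condition forces $n\in G[a-1]$. These terms contribute $o(1)$ by Lemma~\ref{lem:spread} and~\eqref{eq:index}. If $n\ne n'$, then $n/n'$ lies in the group $HU(q_0)$, of order $q^{o(1)}$. Since $|\fa(n)|\le n^{-1/2}q^{o(1)}$, these terms contribute $o(1)$ by Lemma~\ref{lem:pairs}. We now let $\gamma\to0$.
\end{proof}

\begin{lem}\label{lem:dual}
Let $s^*$ be the product of the $p\in\cP$ with $p\,\|\,q$, and assume that $\log s^*/\log q$ converges. Let $D=W\overline AM$. Then $\Av_{\chi\in\cX}|D(\chi)|^2\ll1$, and uniformly for generic $a$,
\[
\Av_{\chi\in\cY}D(\chi^a)\overline{D(\chi)}=o(1).
\]
\end{lem}

\begin{proof}
The first bound holds because $|D|=|AM|$. Put $\rho=\chi^{a-1}$. This character is determined by $\chi^d$, that is, by the restriction of $\chi$ to $H$. Exchanging the two mollifiers, we write
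\begin{equation}\label{eq:swap}
D(\chi^a)\overline{D(\chi)}=\frac{W(\chi\rho)}{W(\chi)}\cdot A(\chi)M(\chi\rho)\cdot\overline{A(\chi\rho)M(\chi)}.
\end{equation}
For fixed $\rho$, both $A(\chi)M(\chi\rho)$ and $A(\chi\rho)M(\chi)$ are Dirichlet polynomials in $\chi$ of length $q^{1-\theta}$, with coefficients at most $n^{-1/2}q^{o(1)}$.

Let $q_1$ be the product of $q_0$ and of all $p^e\,\|\,q$ with $p\in\cP$ and $e\ge2$, except that the factor $\ell^e$ is replaced by $\ell^{i+2}$ if $e\ge2(i+2)$. By Lemma~\ref{lem:select}(i) and~(iv), we have $q_1=q^{o(1)}$. The group $H_\ell$ has exponent dividing $\ell^i$, so $H\subseteq U(q_1s^*)$. Moreover, $\rho_p=1$ for $p\notin\cP$, and the conductor of $\rho_\ell$ divides $\ell^{i+2}$. Hence~\eqref{eq:root} and Lemma~\ref{lem:local} give
\begin{equation}\label{eq:ratio}
\frac{W(\chi\rho)}{W(\chi)}=\zeta\prod_{p\mid s^*}\frac{g(\chi_p\rho_p)^2}{g(\chi_p)^2},
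\end{equation}
where $|\zeta|=1$, and $\zeta$ depends only on $\rho$ and the restriction of $\chi$ to $U(q_1)$.

{\it Case 1: $s^*=q^{o(1)}$.} We partition $\cY$ according to the restriction of $\chi$ to $U(q_1s^*)$. Each part is a full coset of the annihilator of this group, and on it both $\rho$ and the ratio~\eqref{eq:ratio} are constant. Since $q^{1-\theta}<q/(q_1s^*)$, only diagonal terms survive when we average~\eqref{eq:swap} over such a coset. Up to a factor of modulus $1$ and a negligible error, the average is therefore $\sum_y|\fb(y)|^2\rho(y)$.

As $\chi$ runs over $\cX$, the character $\rho$ is uniformly distributed in $\widehat G^{a-1}$, whose annihilator is $G[a-1]$. So
\[
\Av_{\chi\in\cX}\Bigl|\sum_y|\fb(y)|^2\rho(y)\Bigr|^2=\sum_{y/y'\in G[a-1]}|\fb(y)|^2|\fb(y')|^2=o(1)
\]
by Lemma~\ref{lem:spread} and~\eqref{eq:index}. The Cauchy--Schwarz inequality completes this case.

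{\it Case 2: $s^*\ge q^{2\eta}$ for some fixed $0<\eta\le\theta$.} Fix one of the $q^{o(1)}$ values of $\chi^d$ which occur on $\cY$. This fixes $\rho$ and $\nu(\chi)$. Put $s=s^*/\gcd(s^*,\nu(\chi))$. Then $s^*/s=q^{o(1)}$ and $s\ge q^\eta$. For $p\mid s$ the order of $\chi_p^d$ exceeds $2R$. Since $a$ is generic, the order of $\rho_p$ exceeds $2$.

Next we fix the restriction of $\chi$ to the group $HU(q_1s^*/s)$, again in one of $q^{o(1)}$ ways. This makes $\zeta$ and the factors with $p\nmid s$ in~\eqref{eq:ratio} constant. The indicator function of the resulting coset is an average of functions $\chi(t)$ with coefficients of modulus $1$. By Theorem~\ref{thm:bilinear}, the sum of~\eqref{eq:swap} over this coset is at most $q^{1-\eta^2/20+o(1)}$ in absolute value. Since $\#\cY=q^{1+o(1)}$, the result follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

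If the theorem fails, then for some $\varepsilon>0$ there is a sequence of moduli with
\begin{equation}\label{eq:false}
\Omega(\varphi(q))\to\infty,\qquad P_2(q)=q^{o(1)},\qquad\delta_f(q)>\varepsilon.
\end{equation}
We pass to subsequences freely.

We may assume that the exponent in $q$ of each prime $p\mid N$ is either constant or tends to infinity. Let $q'$ be the part of $q$ formed by the primes of the first kind. Then $\delta_f(q)$ is the average of $\delta_{f'}(q/q')$, where $f'$ runs over the newforms attached to the twists of $f$ by primitive characters modulo $q'$. The level of $f'$ involves only primes dividing $N$. Replacing $(f,q)$ by a suitable $(f',q/q')$, we may assume that~\eqref{eq:false} holds with regular moduli. By Lemma~\ref{lem:select}, we may then assume that we are in the setting of Section~\ref{sec:conj}, and that $\log s^*/\log q$ converges.

Let $\cZ$ be the set of primitive $\chi\in\cY$ with $L(1/2,f,\chi)=0$. It is stable under $\Sigma$, and
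\begin{equation}\label{eq:Zlarge}
\#\cZ\ge(\varepsilon+o(1))\varphi^*(q).
\end{equation}
Let $\mathcal W$ be $\cX$ or $\cY$. For any function $D$ we have
\[
\Bigl|\sum_{\chi\in\cZ}D(\chi)\Bigr|^2=\Bigl|\sum_{\chi\in\cZ}\Av_{a\in\Sigma}D(\chi^a)\Bigr|^2
\le\#\cZ\Av_{a\in\Sigma}\sum_{\chi\in\mathcal W}D(\chi^a)\overline{D(\chi)}.
\]
For generic $a$ we apply Lemmas~\ref{lem:direct} and~\ref{lem:dual}. For the other $a$ we use the mean square bounds of the same lemmas. Thus, for every fixed $\theta$,
\begin{equation}\label{eq:small}
\Bigl|\sum_{\chi\in\cZ}(A_uM_u-1)(\chi)\Bigr|+\Bigl|\sum_{\chi\in\cZ}(W\overline{A_u}M_u)(\chi)\Bigr|=o(\varphi^*(q)).
\end{equation}

Fix $J\ge4$, and let $u_1,\ldots,u_J$ be as in Lemma~\ref{lem:window}. By~\eqref{eq:split}, on $\cZ$ we have
\[
-1=(A_{u_j}M_{u_j}-1)+W\overline{A_{u_j}}M_{u_j}+B_{u_j}M_{u_j}
\]
for each $j$. We average over $j$ and sum over $\cZ$. By~\eqref{eq:small}, Lemma~\ref{lem:window} and the Cauchy--Schwarz inequality,
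\[
\#\cZ\ll\left(\#\cZ\,\varphi^*(q)/J\right)^{1/2}+o(\varphi^*(q)),
\]
with an implied constant independent of $J$. For large $J$ this contradicts~\eqref{eq:Zlarge}.

\subsection{Proof of Corollary~\ref{cor:almostall}}

Let $C$ be as in Theorem~\ref{thm:main}. We may assume that $Q$ is large and that $q>\sqrt Q$. The moduli with $P_2(q)>q^{1/C}$ number $O(Q^{1-1/(2C)})$. So it remains to consider those with $\Omega(\varphi(q))<C$. For them, $\varphi^*(q)\gg q$ and $\tau(\Lambda)\ll1$.

Suppose first that $\varphi(q)/\Lambda\le q^{1/5}$. Since $\#\widehat G[n]\le n\varphi(q)/\Lambda$, only $O(q^{39/40})$ characters have order at most $q^{31/40}$. Then $\delta_f(q)\le\varepsilon$ by~\eqref{eq:PT}.

Otherwise, $\varphi(q)/\Lambda$ has a prime factor $\ell>q^{1/(5C)}$, and the Sylow $\ell$-subgroup of $G$ is not cyclic. Hence $q$ is divisible by $\ell^2$ or by two primes congruent to $1$ modulo $\ell$. The number of such $q\le Q$ is
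\[
\ll\sum_{\ell>Q^{1/(10C)}}\frac{Q(\log Q)^2}{\ell^2}\ll Q^{1-1/(11C)},
\]
which proves the corollary.

\end{document}
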